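\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Saturation of weakly unstable shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A shear flow with an inflection point can lose stability when the period of the channel passes a critical value. At distance $\e$ from this threshold the growth rate is of order $\e$. Landau's theory would stop the growth at the amplitude $\e^{1/2}$, and the known rigorous saturation bounds are of that size. Formal critical layer expansions predict instead the \textit{trapping scaling} $\e^{2}$, followed by a slow growth $(\e\nu t)^{2/3}$ when a small viscosity $\nu$ is present.

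We prove both laws, with matching upper and lower bounds, for the two-dimensional Euler and Navier--Stokes equations near a class of odd shear flows that contains the mixing layer and the sinusoidal flow. For the Euler equations, all sufficiently small disturbances remain $O(\e^{2})$ forever, and an open set of arbitrarily small disturbances reaches this size again and again.

The proof uses the Energy-Casimir method with a cut-off Casimir, a device that also appears in Abe's work on force-free magnetic fields. We let the cut-off level shrink with the amplitude of the wave, so that the Casimir sees only the cat's eyes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vorticity equations
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta(\omega-\Omega),\qquad u=\nabla^{\perp}\psi=(\partial_y\psi,-\partial_x\psi),\qquad -\Delta\psi=\omega
\end{equation}
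govern an incompressible fluid with viscosity $\nu\geq0$ in the channel $D=\T\times(-1,1)$, where $\T=\R/(2\pi/k)\mathbb{Z}$. Here $\Omega=-U'$ is the vorticity of a given shear flow $(U(y),0)$ with odd $U$. We denote its stream function by $\Psi$, so that $\Psi'=U$ and $\Psi(\pm1)=0$. On the walls we impose
\begin{equation}\label{BC}
\psi=0,\qquad\text{and}\qquad \omega=\Omega\quad\text{if }\nu>0 .
\end{equation}
The case $\nu=0$ is the Euler equations. For $\nu>0$, the shear flow is sustained by a body force and by a prescribed stress on slip walls. The first condition in \eqref{BC} makes the net flux zero, which a Galilean transformation always achieves.

We write
\[
w=\omega-\Omega,\qquad \phi=\psi-\Psi .
\]
All integrals over $\T$ are normalized so that $\T$ has measure one, and $\|\cdot\|$ is the norm of $L^{2}(D)$. For $w_0\in L^{\infty}(D)$ there is a unique global solution with $w\in C([0,\infty);L^{2})$. If $\nu=0$, it conserves the kinetic energy and the distribution of $\omega$ \cite{Yu}. If $\nu>0$, it lies in $L^{2}_{\rm loc}([0,\infty);H^{1}_0)$ and is smooth for $t>0$ \cite{Lions}. This paper determines how large a small disturbance $w$ becomes when the shear flow is only slightly unstable.

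\subsection{Weakly unstable shear flows}

We assume that $U\in C^{\infty}[-1,1]$ is odd and that
\begin{equation}\label{U}
U'(0)>0,\qquad U>0\ \text{ on }(0,1],\qquad K=-U''/U>0\ \text{ on }[-1,1].
\end{equation}
We also assume that the lowest Dirichlet eigenvalue of $-\partial_y^{2}-K$ is negative. We denote it by $-k_c^{2}$ and its eigenfunction by $f$:
\[
-f''-Kf=-k_c^{2}f,\qquad f(\pm1)=0,\qquad f>0\ \text{ in }(-1,1),\qquad\int_{-1}^{1}f^{2}\,\dd y=1 .
\]
The functions $K$ and $f$ are smooth and even. The two standard examples are the mixing layer $U=\tanh(y/d)$ with small $d$ and the sinusoidal flow $U=\sin by$ with $\pi/2<b<\pi$.

Such flows are linearly unstable for $k<k_c$ \cite{Tollmien}, \cite{Lin03}. Near the threshold, the growth rate is proportional to the supercriticality
\[
\e=k_c^{2}-k^{2},
\]
and the stream function of the growing mode is close to $f(y)e^{ikx}$. We measure the wave by its amplitude
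\[
A(t)=\int_D\phi\,f\,e^{-ikx},\qquad |A|\leq C\|u-(U,0)\|\leq C\|w\| .
\]

\subsection{Nonlinear critical layers}

In the weakly nonlinear theory of Landau and Stuart \cite{Stuart}, a cubic term balances the linear growth at $|A|\sim\e^{1/2}$. This expansion is singular for \eqref{NS} at small viscosity, because the wave moves with the fluid on the line $y=0$. Around this line it opens a row of cat's eyes of width $|A|^{1/2}$, in which the fluid turns over at the rate $|A|^{1/2}$. This rate reaches the growth rate as soon as
\[
|A|\sim\e^{2}.
\]
Matched asymptotic expansions predict that an inviscid wave stops growing at this much smaller size. They also predict that viscosity, by restoring the vorticity gradient in the cat's eyes, lets the wave continue to grow like $t^{2/3}$ \cite{HS}, \cite{CS}, \cite{GL}, \cite{GH}. To our knowledge, neither prediction has been derived rigorously from the equations of motion.

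\subsection{The main results}

In the following theorems, $c$ and $C$ are positive constants that depend only on $U$.

\begin{thm}[Saturation]\label{T1}
Let $\nu\geq0$, $\e\geq0$ and $w_0\in L^{\infty}(D)$. Suppose that $\sigma=\e+\|w_0\|^{2/5}\leq c$. Then
\[
\|w(t)\|\leq C\left(\sigma^{2}+(\sigma\nu t)^{2/3}\right)\qquad\text{for all }t\geq0\text{ with }\nu t\leq\sigma .
\]
In particular, $\|w(t)\|\leq C(\e^{2}+\|w_0\|^{4/5})$ for all time if $\nu=0$.
\end{thm}

Both terms are attained by disturbances that start near the neutral mode. We consider $w_0\in L^{\infty}(D)$ such that
\begin{equation}\label{seed}
\|w_0-\alpha Kf\cos kx\|\leq c\,\e^{1/2}\alpha\qquad\text{for some }0<\alpha\leq\e^{5/2}.
\end{equation}
The size $\alpha$ may be arbitrarily small, and no symmetry is imposed on $w_0$.

\begin{thm}[Trapping scaling]\label{T2}
Let $\nu=0$ and $0<\e\leq c$, and assume \eqref{seed}. Every time interval of length $C\e^{-1}\log(\e^{2}/\alpha)$ contains a time at which $|A|\geq c\e^{2}$. Hence
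\[
c\,\e^{2}\leq\limsup_{t\to\infty}|A(t)|,\qquad \sup_{t\geq0}\|w(t)\|\leq C\e^{2}.
\]
\end{thm}

\begin{thm}[The two-thirds law]\label{T3}
Let $0<\e\leq c$ and $0<\nu\leq c\e^{2}$, and assume \eqref{seed}. Then
\[
c\,(\e\nu t)^{2/3}\leq|A(t)|,\qquad\|w(t)\|\leq C(\e\nu t)^{2/3}
\]
for all $t$ such that
\[
C\Big(\frac1\e+\frac{\e^{2}}{\nu}\Big)\log\frac1\alpha\ \leq\ t\ \leq\ \frac{c\,\e}{\nu}.
\]
\end{thm}

\begin{rem}
The time interval in Theorem \ref{T3} is non-empty when $(\e^{3}+\nu)\log(1/\alpha)\ll\e^{2}$. At its end the amplitude is of order $\e^{4/3}$, far above the inviscid bound, however small $\nu$ is. Thus the limits $\nu\to0$ and $t\to\infty$ do not commute. Theorem \ref{T2} also shows that the inviscid solution does not converge to a shear flow, even weakly.
\end{rem}

\begin{rem}[Scope]
We determine the exponents but not the constants. For $\nu=0$, the lower bound holds at recurring times, and we do not exclude that the amplitude dips in between. The oddness of $U$ is essential to our proof, since it makes $\Omega$ a function of $\Psi$. Asymmetric profiles, no-slip walls, and viscous times beyond $\e/\nu$ are not treated.
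\end{rem}

\subsection{Saturation: formal and rigorous results}

\subsubsection{Critical layer theory}
Steady nonlinear critical layers were introduced by Benney and Bergeron \cite{BB} and by Haberman \cite{Hab}. Huerre and Scott \cite{HS}, Churilov and Shukhman \cite{CS}, Goldstein and Leib \cite{GL}, and Goldstein and Hultgren \cite{GH} studied their evolution in unstable shear layers. The scalings in Theorems \ref{T2} and \ref{T3} come from these formal works.

The same question arose for the Vlasov--Poisson equations. There, the scaling $\e^{2}$ of O'Neil, Winfrey and Malmberg \cite{OWM} competed with the scaling $\e^{1/2}$ of Simon and Rosenbluth \cite{SR}, and Crawford \cite{Cr} gave formal evidence for the former. We refer to \cite{BMT} for a review that covers both plasmas and fluids. Our theorems concern fluids only.

\subsubsection{Rigorous results}
Linear instability implies nonlinear instability for planar Euler flows \cite{Gre}, \cite{BGS}, \cite{Lin04}, and unstable manifolds exist \cite{LZ}. These theorems show that a disturbance reaches some positive size. They do not identify this size as $\e\to0$, and they do not bound it from above.

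The closest earlier work is that of Shepherd \cite{Sh}. He applied Arnold's stability estimates \cite{Ar} to a stable flow near the unstable one and obtained saturation bounds for all time. For weakly unstable flows, this method bounds the squared amplitude by the supercriticality, which is Landau's scaling. Theorem \ref{T1} replaces the exponent $1/2$ by $2$, and Theorem \ref{T2} shows that $2$ is optimal.

\subsection{Ideas and main ingredients}

We write $\Omega=F(\Psi)$ and measure the departure from a steady state by $\delta=\omega-F(\psi)$. Arnold's functional, corrected for the mean flow, then behaves like
\[
\cH\approx\|\delta\|^{2}-\e|A|^{2}.
\]
It gives $\|\delta\|\lesssim\e^{1/2}|A|$ but does not bound $A$. The dual form in which we use it is familiar from \cite{WG}, \cite{Bu}, \cite{LMR}.

\subsubsection{The cut-off Casimir: the first main idea}
Abe \cite{Abe} proved the stability of Chandrasekhar's force-free field by means of Casimirs that are cut off at a level of the transported flux, so that they see only the core of closed field lines. He made them survive the ideal limit by using the extra derivative of the potential and, following Faraco and Lindberg \cite{FL}, by estimating their drift against the dissipation.

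We follow this way of estimating the drift. Our cut-off is in the vorticity and depends on the amplitude. With a smoothed version $g$ of $s\mapsto(-s)_+$, we set
\[
\cC_a=a^{-1/2}\int_Dg\Big(\frac{\omega-\Omega(0)}{a}\Big).
\]
This quantity sees a strip of width $a^{1/2}$. The stream function is smoother than the vorticity, so $F(\psi)$ is uniformly close to an explicit cat's eye pattern in this strip. Hence $\cC_a$ is a convex function of $|A|/a$, up to an error $a^{-5/4}\|\delta\|$. Its conservation means that a wave of amplitude $a$ must have $\|\delta\|\gtrsim a^{5/4}$. Only $\e^{1/2}a$ is available, and so $a\lesssim\e^{2}$. A fractional power of the same origin appears in the formal rearrangement theory of \cite{OPY}. With viscosity, the drift of $\cC_a$ gives the exponent $2/3$.

\subsubsection{Virial functionals: the second main idea}
For the lower bounds, we test \eqref{NS} against regularizations of $fe^{-ikx}/U$. When $\nu=0$, this yields a growing and a decaying coordinate that together control the wave whenever $\cH<0$. The argument is of the ejection type used for dispersive equations \cite{NaS}. When $\nu>0$, it yields a correction of $\cH$ that decreases at a definite rate, in the spirit of hypocoercivity \cite{Vi}, \cite{BW}. Neither argument needs a semigroup estimate or a high Sobolev norm.

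\subsection{Organization of the paper}
Section 2 introduces the pseudo-energy $\cH$. Section 3 studies the cut-off Casimirs and proves Theorem \ref{T1}. Sections 4 and 5 prove Theorems \ref{T2} and \ref{T3}.

\section{The pseudo-energy}

We split the disturbance into the critical wave and a residual, and we compare both with an Arnold-type functional. From now on, $c$ and $C$ depend only on $U$ and may change from line to line. We take $\e$ small, so that in particular $3k_c/4\leq k\leq k_c$.

\subsection{The critical wave}

Since $\Psi'=U$ and $\Omega'=KU$, the functions $\Psi$ and $\Omega$ are even, increase strictly on $[0,1]$, and have non-degenerate minima at $y=0$. A smooth even function is a smooth function of $y^{2}$ \cite{Wh}. It is therefore a smooth function of $\Psi$, and also of $\Omega$. In particular, $\Omega=F(\Psi)$ with $F'(\Psi)=K$. We extend $F$ smoothly to $\R$ so that $F'\geq c$ and $F''$ has compact support, and we set
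\[
\delta=\omega-F(\psi),\qquad\phi_A=2\,\mathrm{Re}(Ae^{ikx})f,\qquad L=-\Delta-K .
\]
Elliptic regularity and the Sobolev and trace inequalities give
\begin{equation}\label{ell}
\|\phi\|_{H^{2}}+\|\phi\|_{L^{\infty}}+\sup_y\|\nabla\phi(\cdot,y)\|_{L^{2}(\T)}\leq C\|w\| .
\end{equation}
Since $u\cdot\nabla F(\psi)=0$, every smooth function $\zeta(x,y)$ vanishing on the walls satisfies
\begin{equation}\label{test}
\frac{\dd}{\dd t}\int_Dw\zeta=\int_D\delta\,U\partial_x\zeta+\int_D\delta\,\nabla^{\perp}\phi\cdot\nabla\zeta-\nu\int_D\nabla w\cdot\nabla\zeta .
\end{equation}

\begin{prop}\label{spec}
The Dirichlet operator $L$ has the eigenvalue $-k_c^{2}$ with eigenfunction $f$, and the eigenvalue $-\e$ with eigenfunctions $fe^{\pm ikx}$. All other eigenvalues are at least $c$.
\end{prop}

\begin{proof}
The eigenvalues are $\lambda_j+n^{2}k^{2}$ with $n\in\mathbb{Z}$, where $\lambda_1=-k_c^{2}<\lambda_2<\cdots$ are those of $-\partial_y^{2}-K$. For $|n|\geq2$ they are at least $4k^{2}-k_c^{2}\geq k_c^{2}$. It remains to show that $\lambda_2>0$. The second eigenfunction $f_2$ is odd, and we may take it positive on $(0,1)$. Since $U''+KU=0$ and $U(0)=0$, integration by parts gives
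\[
\lambda_2\int_0^{1}f_2U\,\dd y=-f_2'(1)U(1)>0 .\qedhere
\]
\end{proof}

\begin{prop}\label{dec}
Let $\|w\|\leq c$, and define $r$ by $w=K\phi_A+\delta+r$. Then
\begin{gather}
\|r\|_{L^{\infty}}+\|\phi-\phi_A\|_{H^{2}}\leq C(\|\delta\|+\|w\|^{2}),\label{r}\\
\int_D\delta\,fe^{-ikx}=-\e A+O(\|w\|^{2}),\label{proj}\\
c\|w\|\leq|A|+\|\delta\|\leq C\|w\| .\label{equiv}
\end{gather}
\end{prop}

\begin{proof}
We have $w-\delta=F(\psi)-F(\Psi)=K\phi+O(\phi^{2})$ pointwise. Thus $\delta=L\phi+O(\phi^{2})$, which gives \eqref{proj}. The map $\phi\mapsto\phi_A$ is a spectral projection of $L$. On its kernel, $L$ has a uniformly bounded inverse by Proposition \ref{spec}. Hence
\[
\|\phi-\phi_A\|_{H^{2}}\leq C\|L\phi\|\leq C(\|\delta\|+\|w\|^{2}).
\]
Since $r=K(\phi-\phi_A)+O(\phi^{2})$, we obtain \eqref{r}. It follows that $\|w\|\leq C(|A|+\|\delta\|+\|w\|^{2})$, and the last term is absorbed. The other inequality in \eqref{equiv} follows from \eqref{ell}.
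\end{proof}

\subsection{The functional}

Let $G$ be a primitive of $F^{-1}$. Then $c\leq G''\leq C$, the derivative $G'''$ is bounded, and $G''(\Omega)=1/K$. Let $\vartheta$ solve $-\vartheta''=f$ with $\vartheta(\pm1)=0$. Since $\vartheta$ is even, there is a smooth function $N$ with $N'(\Omega)=\vartheta$ and with $N''$ of compact support. We set
\[
M=\int_D\big(N(\omega)-N(\Omega)\big),\qquad
\cH=\int_D\big(G(\omega)-G(\Omega)\big)-\frac12\big(\|\nabla\psi\|^{2}-\|\nabla\Psi\|^{2}\big)+k_c^{2}M^{2}.
\]
The term $k_c^{2}M^{2}$ will compensate for the eigenvalue $-k_c^{2}$ of $L$. We also set
\begin{equation}\label{B}
\cB=\int_D\big(G(\omega)-G(F(\psi))-\psi\delta\big)=\frac12\int_DG''(\xi)\,\delta^{2},
\end{equation}
where $\xi$ lies between $F(\psi)$ and $\omega$ at each point. Thus $c\|\delta\|^{2}\leq\cB\leq C\|\delta\|^{2}$.

\begin{lem}\label{coer}
If $\|w\|\leq c$, then
\[
\cB-\e|A|^{2}-C\|w\|^{3}\leq\cH\leq C\|\delta\|^{2}-\e|A|^{2}+C\|w\|^{3}.
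\]
\end{lem}

\begin{proof}
Let $P(s)=sF(s)-G(F(s))$, so that $P'=F$. Then
\[
\cB=\int_D\big(G(\omega)+P(\psi)-\omega\psi\big),\qquad G(\Omega)=\Omega\Psi-P(\Psi).
\]
The kinetic energy difference in $\cH$ equals $\int_D(\Psi w+\frac12\phi w)$. Expanding $\omega\psi=(\Omega+w)(\Psi+\phi)$, we find
\[
\cH-k_c^{2}M^{2}=\cB+\frac12\|\nabla\phi\|^{2}-\int_D\big(P(\psi)-P(\Psi)-\Omega\phi\big)=\cB+\frac12\int_D\phi L\phi+O(\|w\|^{3}).
\]
We write $\phi=\phi_A+mf+\phi^{\perp}$ with $m=\int_D\phi f$. Since $\int_D\vartheta w=m$, we have $M=m+O(\|w\|^{2})$. Therefore
\[
\cH=\cB-\e|A|^{2}+\frac12k_c^{2}m^{2}+\frac12\int_D\phi^{\perp}L\phi^{\perp}+O(\|w\|^{3}).
\]
The third and fourth terms are non-negative by Proposition \ref{spec}. They are at most $C(\|\delta\|^{2}+\|w\|^{4})$ by \eqref{r}.
\end{proof}

\begin{prop}\label{diss}
If $\nu=0$, then $\cH$ is constant in time. If $\nu>0$ and $\|w\|\leq c$, then
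\[
\frac{\dd\cH}{\dd t}\leq-c\nu\|\nabla w\|^{2}+C\nu\|w\|^{2}.
\]
\end{prop}

\begin{proof}
For $\nu=0$, each term of $\cH$ is conserved. For $\nu>0$, the transport term again contributes nothing. The function $G'(\omega)-\psi=G'(\omega)-G'(\Omega)-\phi$ vanishes on the walls, so
\begin{align*}
\frac{\dd}{\dd t}(\cH-k_c^{2}M^{2})&=\nu\int_D(G'(\omega)-\psi)\Delta w\\
&=-\nu\int_D\big(G''(\omega)\nabla w+(G''(\omega)-G''(\Omega))\nabla\Omega-\nabla\phi\big)\cdot\nabla w\\
&\leq-c\nu\|\nabla w\|^{2}+C\nu\|w\|\|\nabla w\| .
\end{align*}
The function $N'(\omega)$ also vanishes on the walls. Hence $\dd M/\dd t=-\nu\int_DN''(\omega)\nabla\omega\cdot\nabla w$, and
\[
\Big|M\frac{\dd M}{\dd t}\Big|\leq C\nu\|w\|\big(\|\nabla w\|+\|\nabla w\|^{2}\big).
\]
We conclude by Young's inequality and the smallness of $\|w\|$.
\end{proof}

\begin{prop}\label{cone}
Let $\e>0$.

\noindent{\rm(i)} If $\|w\|\leq\e$ and $\cH\leq\e\|w\|^{2}$, then
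\[
\|w\|\leq C|A|,\qquad\|\delta\|+\|r\|_{L^{\infty}}\leq C\e^{1/2}|A|,\qquad|\cH|\leq C\e\|w\|^{2}.
\]
{\rm(ii)} If \eqref{seed} holds with a small enough constant, then $c\alpha\leq\|w_0\|\leq C\alpha$ and $\cH(0)\leq-c\e\|w_0\|^{2}$.
\end{prop}

\begin{proof}
In case (i), Lemma \ref{coer} gives $\|\delta\|^{2}\leq C\e\|w\|^{2}$ and $\cH\geq-C\e\|w\|^{2}$. Then \eqref{equiv} gives $\|w\|\leq C|A|$ for small $\e$, and \eqref{r} bounds $r$.

In case (ii), let $q=\|w_0-\alpha Kf\cos kx\|$. Since $-\Delta(f\cos kx)=(K-\e)f\cos kx$, we have $\|\phi(0)-\alpha f\cos kx\|_{H^{2}}\leq C(q+\e\alpha)$. Thus
\[
|A(0)-\alpha/2|+\|\delta(0)\|\leq C(q+\e\alpha+\alpha^{2}).
\]
If $q/(\e^{1/2}\alpha)$ and $\e$ are small, Lemma \ref{coer} gives $\cH(0)\leq-\e\alpha^{2}/8$.
\end{proof}

\section{Cut-off Casimirs}

We show that a Casimir cut off at height $a$ measures $|A|/a$, and we bound its viscous drift. These two facts confine the solution and prove Theorem \ref{T1}.

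\subsection{The amplitude of the cat's eyes}

We fix a smooth convex function $g$ such that $g=0$ on $[1,\infty)$, $g''$ is supported in $[-1,1]$, and $g''(0)>0$. Then $g'$ is bounded. We set
\[
\cC_a=a^{-1/2}\int_Dg\Big(\frac{\omega-\Omega(0)}{a}\Big),\qquad
\Theta(s)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R}g\Big(\frac{\Omega''(0)}{2}Y^{2}+\lambda s\cos X\Big)\dd Y\dd X,
\]
where $\lambda=2K(0)f(0)>0$. The function $\Theta$ is smooth, even and convex, and $\Theta''(0)>0$. Hence, for $s$ in any fixed bounded set,
\begin{equation}\label{Theta}
cs^{2}\leq\Theta(s)-\Theta(0)\leq Cs^{2}.
\end{equation}

\begin{prop}\label{cas}
Let $\|w\|\leq a\leq c$ and $\|\delta\|\leq a^{5/4}$. Then
\begin{gather}
\big|\cC_a-\Theta(|A|/a)\big|\leq C\big(a^{-5/4}\|\delta\|+a^{1/2}\big),\label{read}\\
\frac{\dd\cC_a}{\dd t}\leq C\nu a^{-7/4}\|\nabla w\| .\label{drift}
\end{gather}
For $\nu=0$, the quantity $\cC_a$ is constant in time.
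\end{prop}

\begin{proof}
We have $\Omega-\Omega(0)\geq c_0y^{2}$ for some $c_0>0$. By Proposition \ref{dec}, $|K\phi_A|+|r|\leq C_0a$ for some $C_0$. Let
\[
\Sigma=\{(x,y)\in D\ |\ c_0y^{2}\leq(C_0+1)a+|\delta|\}.
\]
Outside $\Sigma$, both $\omega-\Omega(0)$ and $\Omega-\Omega(0)+K\phi_A$ exceed $a$. The set $\Sigma$ lies in $\{|y|\leq Ca^{1/2}\}\cup\{|\delta|\geq a\}$. By Chebyshev's inequality and the definition of $\Sigma$,
\begin{equation}\label{Sigma}
|\Sigma|\leq Ca^{1/2},\qquad\int_\Sigma y^{2}\leq C\big(a|\Sigma|+|\Sigma|^{1/2}\|\delta\|\big)\leq Ca^{3/2}.
\end{equation}

Since $g$ is Lipschitz, replacing $\omega$ by $\Omega+K\phi_A$ changes $\cC_a$ by at most
\[
Ca^{-3/2}|\Sigma|^{1/2}\|\delta+r\|\leq Ca^{-5/4}(\|\delta\|+a^{2}).
\]
After this replacement, the integrand is supported in $|y|\leq Ca^{1/2}$. As $\Omega$ and $Kf$ are even, in this strip
\[
\Omega-\Omega(0)+K\phi_A=\frac{\Omega''(0)}{2}y^{2}+\lambda|A|\cos(kx+\arg A)+O(a^{2}).
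\]
The substitution $y=a^{1/2}Y$ now gives \eqref{read}.

Let $\nu>0$. For small $a$, the function $g'((\omega-\Omega(0))/a)$ vanishes on the walls. Hence, with $g''$ evaluated at the same argument,
\[
\frac{\dd\cC_a}{\dd t}=-\nu a^{-5/2}\int_Dg''\,(\nabla\Omega+\nabla w)\cdot\nabla w\leq C\nu a^{-5/2}\int_\Sigma|y||\nabla w| ,
\]
where we used $g''\geq0$. The Cauchy--Schwarz inequality and \eqref{Sigma} give \eqref{drift}.
\end{proof}

\subsection{Confinement}

\begin{lem}\label{conf}
There is a constant $\beta\in(0,1/2)$ with the following property. Let $\e\leq\sigma$ and $0<a\leq\sigma\leq\beta a^{1/2}$. Suppose that $\|w(t_1)\|\leq\beta a$ and $\cH(t_1)\leq\sigma a^{2}$. Then $\|w(t)\|\leq a/2$ for all $t\geq t_1$ such that
\begin{equation}\label{time}
\nu(t-t_1)\leq\min\{\sigma,\ \beta a^{3/2}/\sigma\}.
\end{equation}
\end{lem}

\begin{proof}
The hypotheses imply $a\leq\sigma\leq\beta^{2}$. Let $t$ satisfy \eqref{time}, and suppose that $\|w\|\leq a$ on $[t_1,t]$. By Lemma \ref{coer} and Proposition \ref{diss}, for $s\in[t_1,t]$,
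\begin{equation}\label{budget}
\|\delta(s)\|^{2}+\nu\int_{t_1}^{s}\|\nabla w\|^{2}\dd t'\leq C\big(\sigma+\nu(t-t_1)+\e+a\big)a^{2}\leq C\sigma a^{2}\leq C\beta a^{5/2}.
\end{equation}
For small $\beta$, Proposition \ref{cas} therefore applies on $[t_1,t]$, and the right-hand side of \eqref{read} is at most $C\beta^{1/2}$. By \eqref{drift}, \eqref{budget} and \eqref{time},
\[
\cC_a(t)-\cC_a(t_1)\leq Ca^{-7/4}\big(\nu(t-t_1)\big)^{1/2}(\sigma a^{2})^{1/2}\leq C\beta^{1/2}.
\]
It follows that
\[
\Theta(|A(t)|/a)\leq\Theta(|A(t_1)|/a)+C\beta^{1/2}\leq\Theta(0)+C\beta^{1/2}.
\]
By \eqref{Theta}, $|A(t)|\leq C\beta^{1/4}a$. Then \eqref{equiv} and \eqref{budget} give $\|w(t)\|\leq C\beta^{1/4}a\leq a/2$ for small $\beta$. Since $\|w\|$ is continuous in time, it cannot reach $a$ while \eqref{time} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\sigma=0$, then $w=0$. Otherwise we fix $t$ with $\nu t\leq\sigma$ and set
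\[
a=C_1\big(\sigma^{2}+(\sigma\nu t)^{2/3}\big).
\]
For a large constant $C_1$, we have $\sigma\leq\beta a^{1/2}$ and $\nu t\leq\beta a^{3/2}/\sigma$. We also have $\|w_0\|\leq\sigma^{5/2}\leq\beta a$ and $\cH(0)\leq C\sigma^{5}\leq\sigma a^{2}$. Finally, $a\leq2C_1\sigma^{4/3}\leq\sigma$ for small $\sigma$. Lemma \ref{conf} with $t_1=0$ gives $\|w(t)\|\leq a/2$.
\end{proof}

\section{Inviscid critical layers}

We prove Theorem \ref{T2} by following two coordinates, one growing and one decaying. In this section $\nu=0$ and \eqref{seed} holds.

By Proposition \ref{cone} (ii), we have $\sigma\leq C\e$ in Theorem \ref{T1}, so $\|w(t)\|\leq C\e^{2}$ for all $t$. The functional $\cH$ is constant and at most $-c\e\alpha^{2}$. Proposition \ref{cone} (i) then gives, at all times,
\begin{equation}\label{stand}
c\alpha\leq\|w\|\leq C|A|\leq C\e^{2},\qquad\|\delta\|+\|r\|_{L^{\infty}}\leq C\e^{1/2}|A| .
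\end{equation}

\subsection{The hyperbolic coordinates}

Let $p=K(0)f(0)^{2}/U'(0)$. By the substitution $y=\ell Y$ and dominated convergence, as $\ell\to0$,
\begin{equation}\label{ints}
\int_{-1}^{1}\frac{\ell^{2}Kf^{2}}{U^{2}+\ell^{2}}\dd y=(\pi p+o(1))\ell,\qquad
\int_{-1}^{1}\frac{\ell^{4}Kf^{2}}{(U^{2}+\ell^{2})^{2}}\dd y=\Big(\frac{\pi p}{2}+o(1)\Big)\ell .
\end{equation}
The first integral is increasing in $\ell$. We choose $\ell>0$ so that it equals $\e$. Then $c\e\leq\ell\leq C\e$. We set
\[
\zeta_\pm=\frac{fe^{-ikx}}{U\mp i\ell},\qquad z_\pm=\int_Dw\zeta_\pm .
\]

\begin{prop}\label{ode}
We have $|z_\pm|\leq C|A|$ and
\[
\Big|\frac{\dd z_\pm}{\dd t}\mp k\ell z_\pm\Big|\leq C\big(\e^{1/2}|\log\e|+\e^{-2}|A|\big)\,\e|A| .
\]
\end{prop}

\begin{proof}
Since $|U\mp i\ell|\geq c(\ell+|y|)$,
\[
|\zeta_\pm|\leq\frac{C}{\ell+|y|},\qquad|\nabla\zeta_\pm|\leq\frac{C}{(\ell+|y|)^{2}}.
\]
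As $U$ is odd and $Kf^{2}$ is even, the choice of $\ell$ gives $\int_DK\phi_A\zeta_\pm=\pm i\e A/\ell$. By \eqref{stand},
\begin{equation}\label{zsplit}
z_\pm=\pm\frac{i\e}{\ell}A+\int_D\delta\zeta_\pm+O(\e^{1/2}|\log\e||A|).
\end{equation}
The integral is at most $C\ell^{-1/2}\|\delta\|\leq C|A|$. This proves the first bound.

We next use \eqref{test}. We have $U\partial_x\zeta_\pm=-ikfe^{-ikx}\pm k\ell\zeta_\pm$. By \eqref{proj} and \eqref{zsplit},
\[
\int_D\delta\,U\partial_x\zeta_\pm=ik\e A\pm k\ell\Big(z_\pm\mp\frac{i\e}{\ell}A\Big)+O\big(|A|^{2}+\e^{3/2}|\log\e||A|\big).
\]
The two terms containing $ik\e A$ cancel. Finally, by \eqref{ell} and \eqref{stand},
\[
\Big|\int_D\delta\,\nabla^{\perp}\phi\cdot\nabla\zeta_\pm\Big|\leq C\ell^{-3/2}\|\delta\|\|w\|\leq C\e^{-1}|A|^{2}.\qedhere
\]
\end{proof}

The next estimate uses the sign of $\cH$ and the factor $1/2$ between the two integrals in \eqref{ints}.

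\begin{prop}\label{low}
We have $|z_+-z_-|\geq c|A|$.
\end{prop}

\begin{proof}
Let $\chi=\ell^{2}(U^{2}+\ell^{2})^{-1}fe^{-ikx}$. Then $\int_DK\phi_A\chi=\e A$ and $\int_D|\chi|\leq C\e$. Hence
\begin{equation}\label{diffz}
\frac{\ell}{2i}(z_+-z_-)=\int_Dw\chi=\e A+\int_D\delta\chi+O(\e^{3/2}|A|).
\end{equation}
Let $E=\{|\delta|\leq\e\}$. The complement of $E$ contributes at most $C\e^{-1}\|\delta\|^{2}\leq C\e^{2}|A|$ to $\int_D\delta\chi$.

On $E$, the intermediate value $\xi$ in \eqref{B} satisfies $|\xi-\Omega|\leq C\e$, so $G''(\xi)\geq(1-C\e)/K$. By Lemma \ref{coer}, $\cH<0$ and \eqref{stand},
\[
\int_E\frac{\delta^{2}}{K}\leq2(1+C\e)\cB\leq2(1+C\e)\,\e|A|^{2}.
\]
We choose $\theta\in\R$ such that $|\int_E\delta\chi|=\int_E\delta\,\mathrm{Re}(e^{i\theta}\chi)$. The mean of $\cos^{2}$ is $1/2$, so \eqref{ints} gives
\[
\int_DK\big(\mathrm{Re}(e^{i\theta}\chi)\big)^{2}=\Big(\frac14+o(1)\Big)\e\qquad\text{as }\e\to0 .
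\]
By the Cauchy--Schwarz inequality, $|\int_E\delta\chi|\leq(2^{-1/2}+o(1))\e|A|$. For small $\e$, the right-hand side of \eqref{diffz} therefore has modulus at least $\e|A|/5$.
\end{proof}

\subsection{Ejection}

\begin{proof}[Proof of Theorem \ref{T2}]
The upper bound is contained in \eqref{stand}. Let $\cV=|z_+|^{2}-|z_-|^{2}$, and let $I$ be a time interval on which $|A|\leq c_*\e^{2}$. If $c_*$ and $\e$ are small, Propositions \ref{ode} and \ref{low} give on $I$
\[
\frac{\dd\cV}{\dd t}\geq2k\ell\big(|z_+|^{2}+|z_-|^{2}\big)-C\big(\e^{1/2}|\log\e|+c_*\big)\e|A|^{2}\geq c\e|A|^{2}.
\]
Since $|\cV|\leq C|A|^{2}$ and $|A|\geq c\alpha$, the right-hand side is at least $c\e(\cV^{2}+\alpha^{4})^{1/2}$. Thus $\operatorname{arsinh}(\cV/\alpha^{2})$ increases on $I$ at a rate of at least $c\e$. Its modulus is at most $C\log(\e^{2}/\alpha)$, because $|\cV|\leq C\e^{4}$ and $\e^{2}/\alpha\geq\e^{-1/2}$. Hence $I$ has length at most $C\e^{-1}\log(\e^{2}/\alpha)$.
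\end{proof}

\section{Viscous critical layers}

We prove Theorem \ref{T3}. We first show that a wave forces a vorticity gradient in its critical layer, and hence forces $\cH$ to decrease. We then follow the growth through a geometric sequence of layer widths. In this section $\nu>0$ and $\e>0$.

\subsection{The virial estimate}

We consider widths $\ell$ such that
\begin{equation}\label{range}
R(\e+\nu^{1/3})\leq\ell\leq c_1\e^{2/3},
\end{equation}
where the large constant $R$ and the small constant $c_1\leq1$ are fixed below. We work at times when
\begin{equation}\label{regime}
\|w\|\leq\ell^{2},\qquad\cH\leq\e\|w\|^{2}.
\end{equation}
Since $\ell^{2}\leq\e$, Proposition \ref{cone} (i) applies at these times.

We fix even functions $\eta_0,\eta_1\in C_c^{\infty}(-1,1)$ such that $\eta_0=1$ near $0$, $\int\eta_0=0$, and $\int\eta_1=1$. We set
\[
\zeta=\frac{f(y)-f(0)\eta_0(y/\ell)}{U(y)}e^{-ikx},\qquad\chi=\frac1\ell\,\eta_1(y/\ell)\,e^{-ikx},
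\]
and
\[
z=\int_Dw\zeta,\qquad b=\int_Dw\chi,\qquad\cV_\ell=\mathrm{Im}(z\bar b).
\]

\begin{prop}\label{vir}
If $R$ is large, then \eqref{range} and \eqref{regime} imply
\[
|\cV_\ell|\leq C\|w\|^{2},\qquad\frac{\dd\cV_\ell}{\dd t}\geq c\e\|w\|^{2}-C\e^{-1}\ell^{3}\|\nabla w\|^{2},
\]
with constants independent of $R$ and $c_1$.
\end{prop}

\begin{proof}
The functions $\zeta$ and $\chi$ are smooth and vanish on the walls. They satisfy
\[
|\zeta|+|\chi|\leq\frac{C}{\ell+|y|},\qquad|\nabla\zeta|+|\nabla\chi|\leq\frac{C}{(\ell+|y|)^{2}}.
\]
By Proposition \ref{cone} (i), $\delta+r$ contributes at most $C(\e/\ell)^{1/2}|A|$ to $z$ and to $b$. Since $\zeta$ is odd in $y$, we have $\int_DK\phi_A\zeta=0$. Thus
\begin{equation}\label{zb}
|z|\leq C|A|,\qquad|b-K(0)f(0)A|\leq C(R^{-1/2}+\ell)|A| .
\end{equation}
This gives the bound on $\cV_\ell$. It also gives $\mathrm{Re}(A\bar b)\geq c|A|^{2}$ for large $R$ and small $\e$.

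We claim that
\begin{equation}\label{dzb}
\Big|\frac{\dd z}{\dd t}-ik\e A\Big|+\Big|\frac{\dd b}{\dd t}\Big|\leq C\ell^{3/2}\|\nabla w\| .
\end{equation}
Since $w$ vanishes on the walls, $\|w\|\leq C\|\nabla w\|$. From $\delta=w-(F(\psi)-F(\Psi))$ we then get $\|\nabla\delta\|\leq C\|\nabla w\|$. We estimate the three terms of \eqref{test} in turn.

Let $h(y)$ be bounded by $C$, supported in $|y|\leq\ell$, and of mean zero. Its primitive is supported in the same interval and has $L^{2}$-norm at most $C\ell^{3/2}$. Hence
\[
\Big|\int_D\delta\,he^{-ikx}\Big|\leq C\ell^{3/2}\|\nabla w\| .
\]
This applies to $h=\eta_0(y/\ell)$ and to the odd function $h=\ell^{-1}U\eta_1(y/\ell)$. Together with \eqref{proj} and $\|w\|^{2}\leq C\ell^{2}\|\nabla w\|$, it gives
\[
\Big|\int_D\delta\,U\partial_x\zeta-ik\e A\Big|+\Big|\int_D\delta\,U\partial_x\chi\Big|\leq C\ell^{3/2}\|\nabla w\| .
\]
In the second term of \eqref{test}, we integrate by parts and use \eqref{ell} and \eqref{regime}:
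\[
\Big|\int_D\zeta\,\nabla^{\perp}\phi\cdot\nabla\delta\Big|\leq C\ell^{-1/2}\|w\|\|\nabla\delta\|\leq C\ell^{3/2}\|\nabla w\| .
\]
The viscous term is at most $C\nu\ell^{-3/2}\|\nabla w\|\leq C\ell^{3/2}\|\nabla w\|$. The same two bounds hold for $\chi$. This proves \eqref{dzb}.

By \eqref{zb} and \eqref{dzb},
\[
\frac{\dd\cV_\ell}{\dd t}\geq k\e\,\mathrm{Re}(A\bar b)-C|A|\ell^{3/2}\|\nabla w\| .
\]
Young's inequality and $\|w\|\leq C|A|$ complete the proof.
\end{proof}

\subsection{Growth at one scale}

Let $\beta$ be the constant of Lemma \ref{conf}.

\begin{lem}\label{stage}
There are constants $\kappa$, $R$ and $c_1$ with the following property. Let $\ell$ satisfy \eqref{range}, and suppose that
\[
0<\|w(t_1)\|\leq\beta\ell^{2},\qquad\cH(t_1)\leq-\kappa\e\|w(t_1)\|^{2}.
\]
Then there is a first time $t_2>t_1$ at which $\|w\|=\ell^{2}$. Moreover,
\begin{gather}
|A(t)|\geq c\|w(t_1)\|\exp\big(c\e\nu\ell^{-3}(t-t_1)\big)\qquad\text{for }t_1\leq t\leq t_2,\label{grow}\\
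\cH(t_2)\leq-\kappa\e\|w(t_2)\|^{2}.\label{renew}
\end{gather}
The constant $\kappa$ can be chosen so that \eqref{seed} implies $\cH(0)\leq-\kappa\e\|w_0\|^{2}$.
\end{lem}

\begin{proof}
We set $\cH_\ell=\cH-\gamma\e\nu\ell^{-3}\cV_\ell$. We fix $\gamma>0$ so small that the gradient term of Proposition \ref{vir} is absorbed by that of Proposition \ref{diss}. As long as \eqref{regime} holds, we obtain
\[
\frac{\dd\cH_\ell}{\dd t}\leq-\nu\big(c\gamma\e^{2}\ell^{-3}-C\big)\|w\|^{2}.
\]
Since $\e^{2}\ell^{-3}\geq c_1^{-3}$ and $\nu\ell^{-3}\leq R^{-3}$, a small choice of $c_1$ gives
\begin{equation}\label{Hl}
\frac{\dd\cH_\ell}{\dd t}\leq-c_2\e^{2}\nu\ell^{-3}\|w\|^{2},\qquad|\cH_\ell-\cH|\leq C_2R^{-3}\e\|w\|^{2},
\end{equation}
where $c_2$ and $C_2$ do not depend on $R$. We choose $\kappa\leq\min\{1,c_2\beta^{3}/2\}$, smaller than the constant in Proposition \ref{cone} (ii). We then choose $R\geq1/\beta$ so large that Proposition \ref{vir} holds and $C_2R^{-3}\leq\kappa/2$.

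With these choices, $\cH_\ell(t_1)\leq-\frac\kappa2\e\|w(t_1)\|^{2}<0$. As long as \eqref{regime} holds, $\cH_\ell$ decreases. Hence $w\neq0$ and $\cH\leq\frac12\e\|w\|^{2}$. By continuity, \eqref{regime} persists until $\|w\|$ reaches $\ell^{2}$.

During this time, $0<-\cH_\ell\leq C\e\|w\|^{2}$ by Proposition \ref{cone} (i). Thus \eqref{Hl} gives
\[
\frac{\dd}{\dd t}(-\cH_\ell)\geq c\e\nu\ell^{-3}(-\cH_\ell).
\]
Since $-\cH_\ell\leq C\e|A|^{2}$, this proves \eqref{grow}. It also shows that $t_2$ is finite.

Let $s\in[t_1,t_2)$ be the last time at which $\|w\|=\beta\ell^{2}$. We apply Lemma \ref{conf} at time $s$ with $a=\ell^{2}$ and $\sigma=\e$. Its hypotheses follow from \eqref{range}, \eqref{regime} and $R\geq1/\beta$. Since $\ell^{3}\leq\e^{2}$, it gives $\nu(t_2-s)\geq\beta\ell^{3}/\e$. We integrate \eqref{Hl} over $[s,t_2]$, where $\|w\|\geq\beta\ell^{2}$, and obtain
\[
\cH_\ell(t_2)\leq-c_2\beta^{3}\e\ell^{4}\leq-2\kappa\e\|w(t_2)\|^{2}.
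\]
The second estimate in \eqref{Hl} now gives \eqref{renew}.
\end{proof}

\subsection{The two-thirds law}

\begin{proof}[Proof of Theorem \ref{T3}]
In the stated time interval we have $\e\nu t\geq\e^{3}$ and $\nu t\leq\e$. Since $\e\leq\sigma\leq C\e$, the upper bound follows from Theorem \ref{T1}.

For the lower bound, we set
\[
\ell_n=\beta^{-n/2}R(\e+\nu^{1/3}),\qquad n\geq0 .
\]
The width $\ell_0$ satisfies \eqref{range} if $\e$ and $\nu/\e^{2}$ are small. Moreover, $\|w_0\|\leq C\e^{5/2}\leq\beta\ell_0^{2}$. By Lemma \ref{stage}, $\|w\|$ reaches $\ell_0^{2}$ at a time $T_0$. By \eqref{grow},
\[
T_0\leq\frac{C\ell_0^{3}}{\e\nu}\log\frac1\alpha\leq C\Big(\frac1\e+\frac{\e^{2}}{\nu}\Big)\log\frac1\alpha .
\]

Let $n\geq1$, and suppose that we have found a time $T_{n-1}\leq c_3\e/\nu$ at which
\[
\|w\|=\ell_{n-1}^{2}=\beta\ell_n^{2},\qquad\cH\leq-\kappa\e\|w\|^{2}.
\]
Theorem \ref{T1} gives $\ell_n^{2}\leq C(\e^{2}+c_3^{2/3}\e^{4/3})$. Thus $\ell_n$ satisfies \eqref{range} if $c_3$ and $\e$ are small. Lemma \ref{stage} provides a next time $T_n$, at which $\|w\|=\ell_n^{2}$ and \eqref{renew} holds. By \eqref{grow},
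\[
|A|\geq c\ell_n^{2}\ \text{ on }[T_{n-1},T_n],\qquad\e\nu(T_n-T_{n-1})\leq C\ell_n^{3}.
\]
The widths grow geometrically and are bounded by $c_1\e^{2/3}$. Hence $T_n$ exceeds $c_3\e/\nu$ after finitely many steps.

Now let $2T_0\leq t\leq c_3\e/\nu$. Then $t\in[T_{n-1},T_n]$ for some $n\geq1$. Summing the geometric series, we get
\[
\frac12\e\nu t\leq\e\nu(T_n-T_0)\leq C\ell_n^{3}.
\]
Therefore $|A(t)|\geq c\ell_n^{2}\geq c(\e\nu t)^{2/3}$.
\end{proof}

\end{document}
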